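\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{alphThm}{Theorem}
\renewcommand{\thealphThm}{\Alph{alphThm}}
\newtheorem{corsec}{Corollary}[section]
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{questionsec}[corsec]{Question}
\newtheorem{conditionsec}[corsec]{Condition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{cons}[subsubsection]{Construction}
\newtheorem{fact}[subsubsection]{Fact}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\EG}{\underline{E}\Gamma}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\st}{st}
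\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\title{A converse to Smith theory for aspherical manifolds and the Nielsen realisation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hilman, Kirstein and Kremer solved the Nielsen realisation problem for $C_p$, $p$ odd, on high-dimensional aspherical manifolds with hyperbolic fundamental group, provided the expected fixed points are isolated. We determine which polyhedra of less than half the dimension are singular sets of manifold models for $\EG$: Smith theory gives the only obstruction. The result holds for $C_p$ and all Farrell--Jones groups. If $\EG$ has a finite model, it holds for all odd $p$-groups, with arbitrary isotropy. The fixed sets need not satisfy integral Poincar\'e duality.
\end{abstract}

\section{Introduction}

Nielsen asked whether a finite group of mapping classes of a closed surface always comes from a group action, and Kerckhoff \cite{Ker83} proved that it does. For a closed aspherical manifold $M$ of higher dimension with fundamental group $\pi$, an action of a finite group $G$ gives an extension
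\begin{equation}\label{eq:ext}
1\to\pi\to\Gamma\to G\to 1,
\end{equation}
and a subgroup of $\mathrm{Out}(\pi)$ need not admit one \cite{RS77}. One therefore starts from \eqref{eq:ext}. Write $\EG$ for the universal space for proper actions. A \emph{cocompact manifold model} is a topological manifold without boundary, with a proper cocompact $\Gamma$-action, which is $\Gamma$-homotopy equivalent to $\EG$.

\begin{questionsec}\label{q}
If $G$ has odd order, when does $\EG$ have a cocompact manifold model?
\end{questionsec}

Building on Davis--L\"uck \cite{DL24}, Hilman--Kirstein--Kremer \cite[Thm.~A]{HKK26} constructed such a model when $M$ is orientable of dimension $d\geq5$, $\pi$ is hyperbolic, $G=C_p$, and $\Gamma$ is \emph{pseudofree}, meaning that its nontrivial finite subgroups are self-normalising. Kremer \cite{Kre26a} replaced the last assumption, for $d\geq 6$, by the assumption that $M^{hC_p}$ is homotopy equivalent to a PL manifold of dimension at most $(d-2)/2$. He then extended this to semifree homotopy actions of periodic groups of odd order \cite[Cor.~1.3]{Kre26b}. These proofs need the fixed sets to satisfy integral Poincar\'e duality, which fixed sets of actions on aspherical manifolds can fail to do \cite{DL03,FL04}.

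In this article we assume only what Smith theory forces. A \emph{singular model} for $\Gamma$ is a cocompact $\Gamma$-simplicial complex $Z$ whose point stabilisers are finite and nontrivial, and such that $Z^H$ is contractible for every finite $H\neq1$. In other words, $Z$ is a polyhedral model for the singular set $\EG^{>1}$ of points with nontrivial isotropy.

\begin{conditionsec}[Smith condition]
For every prime $p$ and every subgroup $F\leq\Gamma$ of order $p$, the polyhedron $Z^F$ is an $\bbF_p$-homology manifold.
\end{conditionsec}

\begin{alphThm}\label{thm:A}
Consider an extension \eqref{eq:ext} with $G$ of odd order, and a singular model $Z$. Suppose that
\begin{enumerate}
\item[(1)] $\pi=\pi_1(M)$ for a closed orientable aspherical manifold $M$ of dimension $d\geq5$;
\item[(2)] $\pi$ is a Farrell--Jones group, and either $G$ has prime order or $\EG$ has a finite $\Gamma$-CW model;
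\item[(3)] every element of $\Gamma$ fixing more than one point of $Z$ has prime power order.
\end{enumerate}
If $2\dim Z<d$, then $\EG$ has a cocompact manifold model with singular set $\Gamma$-homeomorphic to $Z$ if and only if $Z$ satisfies the Smith condition.
\end{alphThm}

Assumption (2) holds if $\pi$ is hyperbolic \cite{BL12,MS02}. Assumption (3) holds if $G$ is a $p$-group or $Z$ is discrete. Nothing else is asked of the isotropy groups, and no gaps between the dimensions of different fixed sets are required. For $C_p$ we get the following, which contains \cite[Thm.~A]{HKK26} and the main theorem of \cite{Kre26a}. Here $W_\Gamma F=N_\Gamma F/F$.

\begin{corsec}\label{cor:Cp}
Let $G=C_p$ with $p$ odd, let $M$ be as in (1), and let $\pi$ be a Farrell--Jones group. Let $Z_0$ be a compact polyhedron with $2\dim Z_0<d$ which is homotopy equivalent to $\coprod_F BW_\Gamma F$, where $F$ runs through the conjugacy classes of subgroups of order $p$. Then \eqref{eq:ext} is realised by an action on $M$ with fixed set homeomorphic to $Z_0$ if and only if each component of $Z_0$ is an $\bbF_p$-homology manifold. In particular, every pseudofree extension of $\pi$ by $C_p$ is realised.
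\end{corsec}

Since we are not confined to hyperbolic groups, the bound on the dimension can be traded for a torus factor.

\begin{corsec}\label{cor:stable}
Let $G$ be a $p$-group with $p$ odd, let $M$ be as in (1), and let $\pi$ be a Farrell--Jones group. Suppose that $\EG$ has a cocompact simplicial model whose singular set, of any dimension, satisfies the Smith condition. Then for all large $r$ the group $\bbZ[G]^r\rtimes\Gamma$ is realised by a $G$-action on $M\times T^{r|G|}$.
\end{corsec}

The inequality $2\dim Z<d$ is the natural limit: for $2\dim Z=d$, Block--Weinberger \cite[\S2.2]{BW08} find a self-intersection obstruction to embedding the fixed set. (We have not checked (2) for their groups.) Theorem~\ref{thm:A} still falls short of a full answer to Question~\ref{q} in this range. It says nothing about singular sets which are not polyhedra. Also, we have not been able to remove (3), which serves to control $K_{-1}$. Thus \cite[Cor.~1.3]{Kre26b} is not covered when, say, $C_{15}$ has a fixed set of positive dimension.

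\subsection{Poincar\'e complements}

We follow the plan of \cite{DL24,Kre26a}: find the complement of the singular set up to homotopy, make it a manifold by surgery, and glue the singular set back in. In our situation $Z$ has no normal spherical fibration. Its place is taken by a family of Poincar\'e spaces, one for each simplex of $Z$. We call the resulting structure a \emph{Poincar\'e complement} (Definition~\ref{def:complement}).

\begin{alphThm}\label{thm:B}
Let $G$ have odd order and assume (1). A singular model $Z$ with $2\dim Z<d$ which satisfies the Smith condition has a Poincar\'e complement, and $\dim Z\leq d-4$.
\end{alphThm}

\begin{alphThm}\label{thm:C}
Let $G$ have odd order and assume (1)--(3). If $Z$ has a Poincar\'e complement and $\dim Z\leq d-4$, then $Z$ is the singular set of a cocompact manifold model for $\EG$.
\end{alphThm}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
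The components of the fixed set of a homeomorphism of order $p$ of a manifold are $\bbF_p$-homology manifolds \cite[V.16.32]{Bre97}. So the Smith condition is necessary. It is sufficient by Theorems~\ref{thm:B} and~\ref{thm:C}.
\end{proof}

Several ideas are borrowed. Building an action block by block over an $\bbF_p$-homology manifold goes back to Jones \cite{Jon72}; see also \cite[Problem~4.1]{Qui06}. For semifree Poincar\'e spaces with $2\dim Z+2\leq d$, complements were constructed by Kirstein--Kremer \cite{KK25}. Lemmas~\ref{lem:smith} and~\ref{lem:local} are simplexwise relatives of the arguments with induced spectra in \cite{HKK26}, and Lemma~\ref{lem:realise} is a variant of Klein's cell truncation \cite{Kle99}. We use Quinn's blocked surgery \cite{Qui70} and the teardrop topology of \cite{HTWW00}. As in \cite{DL24}, the resolution obstruction is removed by comparison with $M$.

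\subsection*{Structural overview}
In \S\ref{sec:rec} we define Poincar\'e complements and state the results we quote. Theorem~\ref{thm:B} is proved in \S\ref{sec:B}, Theorem~\ref{thm:C} in \S\ref{sec:C}, and the corollaries in \S\ref{sec:app}.

\subsection*{Conventions}
Manifolds are topological. In \S\ref{sec:B}, group actions on spaces, spectra and chain complexes are understood in the Borel sense, limits and colimits are homotopy limits and colimits, and spaces with an action are modelled by free CW complexes. An object is \emph{$r$-connective} if its homotopy groups (for a complex, its homology groups) vanish below degree $r$. A complex is \emph{perfect} if it is equivalent to a bounded complex of finitely generated projective modules.

\section{Recollections}\label{sec:rec}

From now on $G$ has odd order, (1) holds, $M$ is oriented, and $Z$ is a singular model. Put $k=\dim Z$ and $c=d-k$. After subdividing twice, the stabiliser $\Gamma_\sigma$ of a simplex $\sigma$ fixes it pointwise, and $Z/\Gamma$ and $\wh Z=Z/\pi$ are simplicial complexes whose simplices are the orbits of simplices. We write $|\sigma|$ for the dimension, $\mathring\sigma$ for the interior, $\st\sigma$ for the open star and $D_\sigma$ for the dual cone of $\sigma$.

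\subsection{Poincar\'e ads}

Consider a free $\Gamma$-CW complex $\wt C$ with subcomplexes $S_\sigma$, one for each simplex of $Z$. We require that $\gamma S_\sigma=S_{\gamma\sigma}$ and $S_\sigma\cap S_\tau=S_{\sigma\cup\tau}$, the latter being empty if $\sigma\cup\tau$ is not a simplex. Put
\[
\partial S_\sigma=\bigcup_{\tau\supsetneq\sigma}S_\tau,\qquad \wt L=\bigcup_\sigma S_\sigma,\qquad C=\wt C/\Gamma,\qquad L=\wt L/\Gamma,\qquad L_\sigma=S_\sigma/\Gamma_\sigma .
\]
Then $(C;L_\sigma)$ is an ad in the sense of Wall \cite{Wal99}. It is \emph{Poincar\'e} of dimension $d$ if $(C,L)$ and the $(L_\sigma,\partial L_\sigma)$ are oriented Poincar\'e pairs of dimensions $d$ and $d-1-|\sigma|$, with fundamental classes related by the boundary maps. Quotients by $\pi$ are marked with a hat.

By downward induction on $|\sigma|$, let $N_\sigma$ be the cone on
\[
\dot N_\sigma=S_\sigma\cup\partial N_\sigma,\qquad\text{where }\partial N_\sigma=\bigcup_{\tau\supsetneq\sigma}N_\tau .
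\]
The union $\wt N$ of the $N_\sigma$ has singular set $Z$ and is $\Gamma$-homotopy equivalent to $Z$. The inclusion $\wt L\subset\wt N$ is equivalent to the projection $\bigcup_\sigma S_\sigma\times\sigma\to Z$.

\begin{defn}\label{def:complement}
The family $(\wt C;S_\sigma)$ is a \emph{Poincar\'e complement} of $Z$ if
\begin{enumerate}
\item[(a)] $\wt C$ and all $S_\sigma$ are simply connected, and $\wt C\cup_{\wt L}\wt N$ is contractible, hence a model for $\EG$;
\item[(b)] $(C;L_\sigma)$ is a finitely dominated Poincar\'e ad of dimension $d$, and each $(N_\sigma,\dot N_\sigma)$ is a Poincar\'e pair of dimension $d-|\sigma|$. All fundamental classes are induced by that of $M\simeq\wh C\cup_{\wh L}\wh N$.
\end{enumerate}
\end{defn}

\begin{fact}[{\cite[\S2]{Wal99}, \cite{KQS22}}]\label{fact:PD}
Poincar\'e ads with matching fundamental classes can be glued along faces. If a space $X_1\cup_{X_0}X_2$ and the pair $(X_2,X_0)$ satisfy duality for corresponding classes and some coefficient system, then so does $(X_1,X_0)$, by the five lemma. A finitely dominated pair is Poincar\'e if a finite cover is. For a regular cover of odd degree, orientations descend.
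\end{fact}

\subsection{The Farrell--Jones conjecture}

A \emph{Farrell--Jones group} is a group satisfying the Full Farrell--Jones Conjecture \cite{Luc25}. This class contains hyperbolic groups, CAT(0) groups and lattices in almost connected Lie groups. It is closed under subgroups, finite index overgroups and finite products. The Borel conjecture holds for its torsionfree members in dimensions at least $5$.

Assume (2). Every infinite virtually cyclic subgroup of $\Gamma$ has the form $F\rtimes_\alpha\bbZ$. The orders of $F$ and $\alpha$ divide $|G|$, since $F$ embeds in $G$. This has the following consequences.

\begin{fact}\label{fact:FJ}
The assembly map $H^\Gamma_n(\EG;\bbL^{-\infty})\to L_n^{-\infty}(\bbZ\Gamma)$ is bijective for all $n$ \cite[Lem.~4.2]{Luc05}. The assembly map $H_n^\Gamma(\EG;\mathbb K)\to K_n(\bbZ\Gamma)$ is bijective for $n<0$. For $n=0$ its cokernel is generated by the images of the groups $NK_0(\bbZ F,\alpha^{\pm1})$. These are $|G|$-power torsion \cite[\S5]{Gru08}, and they vanish if $G$ has prime order \cite{Har87}.
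\end{fact}

\begin{fact}[\cite{Car80}]\label{fact:Carter}
Let $F$ be finite of odd order. Then $K_n(\bbZ F)=0$ for $n\leq-2$, and $K_{-1}(\bbZ F)$ is free abelian of rank $1-r_{\mathbb Q}+\sum_{p\mid |F|}(r_{\mathbb Q_p}-r_{\bbF_p})$, where $r_E$ counts irreducible representations over $E$. If all elements of $F$ have prime power order, this rank is zero. Indeed, $r_{\mathbb Q_p}-r_{\bbF_p}$ then counts the conjugacy classes of nontrivial cyclic $p$-subgroups.
\end{fact}

Let $A\leq\wt K_0(\bbZ\Gamma)$ be generated by the images of the groups $\wt K_0(\bbZ\Gamma_v)$, for $v$ a vertex of $Z$. It is invariant under the duality involution $x\mapsto x^*$. For the projective decoration $p$, let $\Lambda^p_*$ be the homotopy groups of the cofibre of
\[
\colim_{\sigma\in Z/\Gamma}\bbL^p(\bbZ\Gamma_\sigma)\longrightarrow\bbL^p(\bbZ\Gamma),
\]
and similarly for $\Lambda_*^{-\infty}$. For a Poincar\'e complement, these are the quadratic $L$-groups of the ad $(C;L_\sigma)$. Write $\bbL=\bbL(\bbZ)$ for the periodic quadratic $L$-spectrum and $\bbL\langle1\rangle$ for its $1$-connective cover.

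\begin{lem}\label{lem:FJ}
Assume (2) and (3). Then $\wt K_0(\bbZ\Gamma)/A$ is a torsion group without $2$-torsion, and it is zero if $G$ has prime order. For any Poincar\'e complement, assembly is an isomorphism $H_*(C,L;\bbL)\cong\Lambda^p_*$.
\end{lem}

\begin{proof}
Choose a model for $\EG$ with singular set $Z$. By (3) and Fact~\ref{fact:Carter}, the only cells whose stabilisers have nonzero negative $K$-groups are vertices of $Z$. The Atiyah--Hirzebruch spectral sequence and Fact~\ref{fact:FJ} now give the first claim. They also give $K_n(\bbZ\Gamma)=0$ for $n\leq-2$ and $K_{-1}(\bbZ\Gamma)=\bigoplus_{v\in Z/\Gamma}K_{-1}(\bbZ\Gamma_v)$.

For all the rings involved, the cofibre of $\bbL^p\to\bbL^{-\infty}$ thus has homotopy groups $\wh H^*(C_2;K_{-1})$, by the Rothenberg sequence. Hence $\Lambda^p_*\cong\Lambda^{-\infty}_*$. Finally, Fact~\ref{fact:FJ} and excision give
\[
\Lambda_*^{-\infty}\cong H_*^\Gamma(\wt C\cup\wt N,\wt N;\bbL^{-\infty})\cong H_*(C,L;\bbL).\qedhere
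\]
\end{proof}

\subsection{Surgery, ends and manifold recognition}

\begin{fact}\label{fact:surgery}
Consider a Poincar\'e complement with $c\geq4$. A degree one normal map $f$ from a compact manifold pair to $(C,L)$ becomes a map of ads by transversality, and has an obstruction $\theta(f)\in\Lambda^p_d$. Changing the normal invariant alters $\theta(f)$ by the assembly of an element of $H_d(C,L;\bbL\langle1\rangle)$, and all elements occur \cite[\S\S17--18]{Ran92}. If $\theta(f)=0$, then the Wall obstruction of $f\times S^1$, whose target is homotopy finite, vanishes by the product formula \cite{PR80}. So $f\times S^1$ is normally bordant to a homotopy equivalence of ads \cite[Thm.~3.2]{Wal99}, \cite{KS77}.

The faces of $L\times S^1$ have dimension at least $c$. Those of dimension four are closed, with the good fundamental group $\Gamma_\sigma\times\bbZ$. For them, surgery and Wall realisation are provided by \cite[\S11.3]{FQ90}.
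\end{fact}

\begin{fact}[{Sullivan, see \cite[Ch.~5]{MM79}}]\label{fact:Sullivan}
The obstruction to a topological reduction of an oriented stable spherical fibration over $C$ lies in the cohomology group $[C,B(\mathrm{G/Top})]$. It vanishes after inverting $2$ if the fibration is orientable with respect to $KO[\frac12]\simeq\bbL[\frac12]$.
\end{fact}

\begin{fact}[{\cite[Thm.~10.1]{Sie65}, \cite{KS77}}]\label{fact:Sieb}
Let $\epsilon$ be an isolated end of a manifold of dimension at least $6$, at which the boundary is collared. Suppose that $\epsilon$ has a cofinal sequence of connected, finitely dominated neighbourhoods with zero finiteness obstruction, whose inclusions are $\pi_1$-isomorphisms. Then the collar of the boundary extends to a collar of $\epsilon$.
\end{fact}

\begin{fact}[\cite{Qui87,Dav86,DH07}]\label{fact:recognition}
A connected finite-dimensional ANR homology manifold of dimension at least $5$ is a manifold if it has the disjoint discs property and some nonempty open subset is a manifold.
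\end{fact}

\section{Poincar\'e complements below the middle dimension}\label{sec:B}

In this section $Z$ satisfies the Smith condition and $2k<d$, that is,
\[
k<c\qquad\text{and}\qquad d\leq2c-1 .
\]
If $Z$ is empty, then $\Gamma$ is torsionfree, so $B\Gamma$ is finitely dominated by Serre's theorem, and $C=B\Gamma$ is a Poincar\'e complement. We therefore assume $Z\neq\emptyset$.

\subsection{Smith theory and the Euler class}

Let $H$ be finite. Call a bounded $\bbZ H$-complex \emph{cohomologically trivial} if it is equivalent to a bounded complex of projectives. By Rim's theorem \cite[VI.8]{Bro82}, applied to a high syzygy, this holds if and only if its Tate cohomology vanishes for every Sylow subgroup of $H$. Let $\Delta$ be the cone of the augmentation $C_*(Z)\to\bbZ$.

\begin{lem}\label{lem:smith}
The $\bbZ\Gamma$-complex $\Delta$ is perfect. For every simplex $\sigma$, the $\bbZ\Gamma_\sigma$-complex $C_c^*(Z\setminus\st\sigma)$ of compactly supported cochains is cohomologically trivial.
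\end{lem}

\begin{proof}
For a finite subgroup $H\neq1$, put $Z_H=\bigcup_{1\neq J\leq H}Z^J$. The sets $Z^J$ are contractible and closed under intersection, so $Z_H$ is contractible. Hence $\Delta$ is equivalent over $\bbZ H$ to the bounded free complex $C_*(Z,Z_H)[1]$.

The group $\Gamma$ acts properly on a finite-dimensional contractible complex \cite[VIII.3]{Bro82}. Tensoring $\Delta$ with its cellular chains shows that $\Delta$ has finite projective dimension over $\bbZ\Gamma$. The modules $\bbZ$ and $\bbZ[\Gamma/\Gamma_\sigma]$ are of type $FP_\infty$, so $\Delta$ is perfect.

Now let $H\leq\Gamma_\sigma$ be a nontrivial $p$-group. If $F\leq H$ has order $p$, then $Z^F\cap\st\sigma$ is a contractible open subset of the contractible $\bbF_p$-homology manifold $Z^F$. By Poincar\'e duality, $H_c^*(Z^F\setminus\st\sigma;\bbF_p)=0$. For $1\neq J\leq H$, take $F$ central in $J$. Smith's inequality for the action of $J$ on $Z^F\setminus\st\sigma$ gives $H^*_c(Z^J\setminus\st\sigma;\bbF_p)=0$.

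By Mayer--Vietoris, the same holds for $Z_H\setminus\st\sigma$. So $p$ acts invertibly on $C^*_c(Z_H\setminus\st\sigma)$, and the Tate cohomology of this complex vanishes. It is a quotient of $C_c^*(Z\setminus\st\sigma)$ by a bounded complex of free $\bbZ H$-modules, which proves the claim.
\end{proof}

\begin{cons}[The Euler class]\label{cons:euler}
For a locally closed union $U$ of open simplices of $Z$, let $\omega(U)$ be its compactly supported cohomotopy spectrum. It is $(-k)$-connective, and $\bbZ\otimes\omega(U)\simeq C_c^{-*}(U)$.

Consider the duality $\mathrm{map}_\Gamma(-,\bbS[\Gamma])$ on spectra with $\Gamma$-action, and its analogue $(-)^*$ on $\bbZ\Gamma$-complexes. Since $\pi$ has finite index, both restrict to the corresponding dualities for $\pi$. The dual of $\bbS$ is Klein's dualising spectrum $\nu$ \cite{Kle01}. It is a $(-d)$-sphere. The action of $\Gamma$ on its homology is trivial, because $M$ is orientable and $|G|$ is odd.

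The dual of $\Sigma^\infty_+Z$ is $\omega(Z)$. Indeed, pulling back along the proper orbit maps $\Gamma\to Z$ gives an equivariant pairing $\omega(Z)\otimes\Sigma^\infty_+Z\to\omega(\Gamma)=\bbS[\Gamma]$. Its adjoint is an equivalence, as one checks over $\pi$, one free cell at a time.

We dualise $\Sigma_+^\infty Z\to\bbS$ and tensor with $\nu^{-1}$. This gives an equivariant map
\[
e\colon\bbS\to T:=\nu^{-1}\otimes\omega(Z),\qquad\text{with}\qquad \cC:=\bbZ\otimes\fib(e)\simeq\Delta^*[d].
\]
The complex $\cC$ is perfect and connective, so $\Delta$ has projective dimension at most $d$. The map $e_*\colon H_d(\pi)\to H_d(T_{h\pi})$ identifies with the restriction $H^0(\pi)\to H^0(\wh Z)$. Thus
\begin{equation}\label{eq:degree}
e_*[M]=1\in H^0(\wh Z).
\end{equation}
\end{cons}

Let $\mathcal P$ be the poset of simplices of $Z$, with an arrow $\tau\to\sigma$ when $\tau\supseteq\sigma$. Its nerve is the barycentric subdivision of $Z$. We have $\Gamma$-equivariant diagrams of $c$-connective spectra on $\mathcal P$,
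\[
T_\sigma=\nu^{-1}\otimes\omega(\st\sigma),\qquad Q_\sigma=\nu^{-1}\otimes\omega(Z\setminus\st\sigma),
\]
and a cofibre sequence $T_\sigma\to T\to Q_\sigma$. Filtering by open simplices shows that $\colim_{\mathcal P}T_\sigma\simeq T$, and that the cofibre of $\colim_{\tau\supsetneq\sigma}T_\tau\to T_\sigma$ is $\nu^{-1}\otimes\omega(\mathring\sigma)\simeq\bbS^{d-|\sigma|}$.

\begin{lem}\label{lem:local}
There is a map of equivariant diagrams $e_\sigma\colon\bbS\to T_\sigma$, together with a homotopy from the composite $\bbS\to T_\sigma\to T$ to $e$. The complexes $\cC_\sigma=\bbZ\otimes\fib(e_\sigma)$ are perfect over $\bbZ\Gamma_\sigma$. Moreover $c\geq4$.
\end{lem}

\begin{proof}
Let $H\leq\Gamma_\sigma$. By Lemma~\ref{lem:smith}, $\bbZ\otimes Q_\sigma$ is cohomologically trivial. By induction, $(\tau_{\leq n}\bbS\otimes Q_\sigma)^{tH}=0$ for all $n$. The tower $\tau_{\leq n}\bbS\otimes Q_\sigma$ converges to $Q_\sigma$ with increasing connectivity, so $Q_\sigma^{tH}=0$. Hence $Q_\sigma^{hH}\simeq(Q_\sigma)_{hH}$ is $c$-connective.

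The obstruction to lifting $e$ lies in $\pi_0(\lim_{\mathcal P}Q)^{h\Gamma}$. The skeleta of the nerve filter this spectrum by finitely many terms $\Omega^iQ_\sigma^{hH}$ with $i\leq k$ and $H\leq\Gamma_\sigma$. Since $k<c$, the obstruction group is zero.

The cone of $\cC_\sigma\to\cC$ is $\bbZ\otimes\Omega Q_\sigma$, so $\cC_\sigma$ is cohomologically trivial. It has finitely generated homology, and is therefore perfect. For a $k$-simplex $\tau$, the complex $\cC_\tau$ is the fibre of a map $\bbZ\to\bbZ[c]$. So the Tate cohomology of a subgroup of $\Gamma_\tau$ of odd prime order is $c$-periodic. Thus $c$ is even, and $c>d/2>2$.
\end{proof}

\subsection{Realising chain complexes}

Let $Y$ be the space of nullhomotopies of $e$, that is, the fibre of $\Omega^\infty\fib(e)\to\Omega^\infty\bbS$ over the unit. It is an equivariant torsor under $\Omega^{\infty+1}T$, and is simply connected. By adjunction there is an equivariant map $C_*(Y)\to\cC$ over $\bbZ$. We denote its cone by $\cK$.

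After forgetting the action and choosing a base point, this map is induced by the counit $\Sigma^\infty\Omega^\infty(\Omega T)\to\Omega T$. As $\Omega T$ is $(c-1)$-connective, Whitehead's homology suspension theorem \cite{Whi55} gives two facts:
\begin{itemize}
\item $\cK$ is $(2c-1)$-connective;
\item the image of $H_{2c-1}(\cK)\to H_{2c-2}(Y)$ is generated by Pontryagin products of classes in $H_{c-1}(Y)$.
\end{itemize}
In the same way $e_\sigma$ gives a diagram $Y_\sigma$, with maps $C_*(Y_\sigma)\to\cC_\sigma$ whose cones are $(2c-1)$-connective. The homotopy in Lemma~\ref{lem:local} gives compatible maps $Y_\sigma\to Y$.

\begin{lem}\label{lem:realise}
Let $X_0\to X$ be a map of spaces with an action of a group $H$, where $X$ is simply connected. Let $C_*(X)\to\mathcal D$ be a map of $\bbZ H$-complexes whose cone $\mathcal E$ is $(m+1)$-connective, with $m\geq4$. Suppose that the cone $R$ of $C_*(X_0)\to\mathcal D$ has projective dimension at most $m+1$, and that the induced map $R\to\mathcal E$ is null. Then one can attach free cells to $X_0$ to obtain a simply connected space $X'$ over $X$ such that $C_*(X')\to\mathcal D$ is an equivalence.
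\end{lem}

Note that $R\to\mathcal E$ is automatically null if $R$ has projective dimension at most $m$.

\begin{proof}
Attach free cells of dimension less than $m$ to get an $(m-1)$-connected map $X_1\to X$. The cone $R_1$ of $C_*(X_1)\to\mathcal D$ is $m$-connective, of projective dimension at most $m+1$. By the Eilenberg swindle, it is equivalent to a complex $P_{m+1}\to P_m$ of free modules. The map $R_1\to\mathcal E$ is null on $R$, and the cone of $R\to R_1$ has dimension at most $m$. So $R_1\to\mathcal E$ is null, and $C_*(X,X_1)\to R_1$ has a section $s$.

By the Hurewicz theorem, we can attach free $m$-cells along the images under $s$ of a basis of $P_m$. Call the result $X_2$. The new cone is $P_{m+1}[m+1]$, and $s$ shows that $H_{m+1}(X,X_2)\to P_{m+1}$ is onto. The pair $(X,X_2)$ is $(m-1)$-connected and $X_2$ is simply connected. So $\pi_{m+1}(X,X_2)\to H_{m+1}(X,X_2)$ is also onto, by the Blakers--Massey and Hurewicz theorems. Attach free $(m+1)$-cells along lifts of a basis of $P_{m+1}$.
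\end{proof}

\subsection{The link}

\begin{cons}\label{cons:link}
We construct an equivariant diagram of simply connected spaces $S_\sigma\to Y_\sigma$ such that $C_*(S_\sigma)\to\cC_\sigma$ is an equivalence. We work by downward induction on $|\sigma|$, one orbit at a time.

Suppose that $\partial S_\sigma=\colim_{\tau\supsetneq\sigma}S_\tau\to Y_\sigma$ is already defined. The cone $R_\sigma$ of $C_*(\partial S_\sigma)\to\cC_\sigma$ is perfect over $\bbZ\Gamma_\sigma$, by Lemma~\ref{lem:local}. It is the fibre of a map $C_*(D_\sigma,\partial D_\sigma)\to\bbZ[d-|\sigma|]$, so its integral cohomology vanishes above degree $d-1$. Since $\mathrm{Hom}_{\bbZ\Gamma_\sigma}(-,\bbZ\Gamma_\sigma)\cong\mathrm{Hom}_\bbZ(-,\bbZ)$, its projective dimension is at most $d-1\leq2c-2$. Lemma~\ref{lem:realise} with $m=2c-2$ now provides $S_\sigma$.

The quotient $L_\sigma$ has finite fundamental group and perfect chain complex, so it is finitely dominated. Defining $N_\sigma$ as in \S\ref{sec:rec}, we have an equivalence of diagrams
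\begin{equation}\label{eq:NS}
C_*(N_\sigma,S_\sigma)\simeq\bbZ\otimes T_\sigma\simeq C_c^{d-*}(\st\sigma).
\end{equation}
\end{cons}

\begin{prop}\label{prop:link}
The pairs $(N_\sigma,\dot N_\sigma)$ and $(L_\sigma,\partial L_\sigma)$ are Poincar\'e, of dimensions $d-|\sigma|$ and $d-1-|\sigma|$, with compatible fundamental classes. They glue to a Poincar\'e pair $(\wh N,\wh L)$ with fundamental class $1\in H^0(\wh Z)=H_d(\wh N,\wh L)$, and to an oriented Poincar\'e space $L$.
\end{prop}

\begin{proof}
By \eqref{eq:NS}, $C_*(N_\sigma,\dot N_\sigma)\simeq C_c^{d-*}(\mathring\sigma)\simeq\bbZ[d-|\sigma|]$, and the boundary maps between these groups are the simplicial coboundaries. So the class $1$ induces a generator of each of them, and these generators are compatible.

As $N_\sigma$ is contractible, $\dot N_\sigma$ is a homology sphere. It thus satisfies integral duality for the boundary of this generator. By downward induction and gluing, $(\partial N_\sigma,\partial S_\sigma)$ is a Poincar\'e pair for the corresponding class. By Fact~\ref{fact:PD}, $(S_\sigma,\partial S_\sigma)$ satisfies integral duality. Since $S_\sigma$ is simply connected and $\partial S_\sigma$ is Poincar\'e, it is a Poincar\'e pair.

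Gluing shows that $\dot N_\sigma$ is Poincar\'e, and hence so is $(N_\sigma,\dot N_\sigma)$. The remaining statements follow from Fact~\ref{fact:PD}.
\end{proof}

\subsection{The complement}

The maps $S_\sigma\to Y_\sigma\to Y$ combine to a map $\ell\colon\wt L\to Y$. We obtain a map of cofibre sequences
\begin{equation}\label{eq:square}
\begin{array}{ccccc}
C_*(\wt L)&\longrightarrow&C_*(Z)&\longrightarrow&\bbZ\otimes\colim T_\sigma\\
\downarrow&&\downarrow&&\downarrow{\scriptstyle\simeq}\\
\cC&\longrightarrow&\bbZ&\longrightarrow&\bbZ\otimes T .
\end{array}
\end{equation}
The left square is therefore a pushout, and the cone of $C_*(\wt L)\to\cC$ is $\Delta$. To apply Lemma~\ref{lem:realise}, we need the induced map $o\colon\Delta\to\cK$ to vanish. This is automatic if $d\leq2c-2$. In the remaining case it requires a choice.

\begin{lem}\label{lem:edge}
Let $d=2k+1$. Keeping the $e_\sigma$ and the maps $S_\sigma\to Y_\sigma$, one can change the homotopy in Lemma~\ref{lem:local} so that $o$ is null.
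\end{lem}

\begin{proof}
Here $c=k+1$ and $\cK$ is $d$-connective. We first identify $o$ with the class $\ell_*[L]\in H_{2k}(Y_{h\Gamma})$.

Since $\Delta^*[d]\simeq\cC$, the augmentation $\cC\to\bbZ$ corresponds to a class $\mu\in H_d(\Delta_{h\Gamma})$. Evaluation on $\mu$ is the composite isomorphism
\[
[\Delta,\cK]\cong H_d((\cC\otimes\cK)_{h\Gamma})\cong H_d(\cK_{h\Gamma}).
\]
The boundary map $H_d(\cK_{h\Gamma})\to H_{2k}(Y_{h\Gamma})$ is injective, because $H_d(\cC_{h\Gamma})=H^0(\Delta;\bbZ)=0$. It sends $o_*\mu$ to $\ell_*\partial\mu$, where $\partial\mu\in H_{2k}(L)$.

The transfer of $\mu$ to $\pi$ is the image of $[M]$. By \eqref{eq:square}, \eqref{eq:degree} and Proposition~\ref{prop:link}, its boundary is $\pm[\wh L]$. Hence $\partial\mu=\pm[L]$. So, for every choice of the homotopy, $o$ is null if and only if $\ell_*[L]=0$.

Moreover, $\ell_*[L]$ comes from $H_d(\cK)$, and so is the image of a sum of Pontryagin products. The group $H_k(Y)\cong H^k_c(Z)$ is generated by the classes $x_\tau$ dual to the $k$-simplices $\tau$. Up to sign, $x_\tau$ is the image of the fundamental class of $S_\tau\simeq S^k$. It therefore suffices to show that $\ell_*[L]$ can be changed by the image of $\pm x_\tau\cdot y$, for any $k$-simplex $\tau$ and any $y\colon S^k\to\Omega^{\infty+1}T$.

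The homotopy can be changed by any equivariant map $u\colon Z\to\Omega^{\infty+1}T$. This translates $\ell$ by the composite of $u$ with $\wt L\simeq\bigcup S_\sigma\times\sigma\to Z$. Put $F=\Gamma_\tau$. As induction and coinduction agree for spectra, $y$ extends to an $F$-map
\[
\phi\colon\textstyle\prod_{g\in F}S^k\to\Omega^{\infty+1}T,\qquad(s_g)\mapsto\sum_g g\,y(s_g).
\]
On $\tau/\partial\tau=S^k$, let $u$ be the composite of the diagonal with $\phi$. Extend it equivariantly, and by zero outside the orbit of $\tau$. Then $\ell$ changes only on $L_\tau\times\mathring\tau$. So $\ell_*[L]$ changes, up to sign, by the image of the fundamental class under
\[
L_\tau\times S^k\longrightarrow\bigl(S_\tau\times\textstyle\prod_FS^k\bigr)_{hF}\xrightarrow{\ \ell+\phi\ }Y_{h\Gamma}.
\]

The cellular chain complex of $\prod_FS^k$ has zero differential. It is $\bbZ$ in degree $0$. In degrees $k$ and $2k$ it is free over $\bbZ F$, since $|F|$ is odd, and its other terms lie in degrees at least $3k$. As $H_{2k}(L_\tau)=0$, the group $H_{2k}$ of the middle space is torsionfree.

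In this group, $|F|\cdot[L_\tau\times S^k]$ is the image of $\sum_g[S_\tau]\times[S^k_g]$, where $S^k_g$ is the $g$-th factor. All $|F|$ summands have the same image. So $[L_\tau\times S^k]$ is the image of $[S_\tau]\times[S^k_1]$, which maps to $\pm x_\tau\cdot y$ as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We have $c\geq4$ by Lemma~\ref{lem:local}. We may assume that $o$ is null. Lemma~\ref{lem:realise} with $m=2c-2$ then gives a simply connected $\wt C\supset\wt L$ with $C_*(\wt C)\simeq\cC$. Since $\cC$ is perfect and $\Gamma$ is finitely presented, $C$ is finitely dominated.

By \eqref{eq:square}, $\wt C\cup_{\wt L}\wt N$ is acyclic. The $S_\sigma$ are simply connected, so $\wt L\to\wt N$ is an equivalence on fundamental groupoids. By van Kampen's theorem the union is simply connected, and hence contractible.

Thus $M\simeq\wh C\cup_{\wh L}\wh N$. By \eqref{eq:degree} and Proposition~\ref{prop:link}, $[M]$ induces the fundamental class of the Poincar\'e pair $(\wh N,\wh L)$. By Fact~\ref{fact:PD}, $(\wh C,\wh L)$ satisfies duality with coefficients in $\bbZ\pi=\bbZ\pi_1\wh C$. So it is a Poincar\'e pair, and so is $(C,L)$. The fundamental classes are compatible, since their transfers are.
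\end{proof}

\section{From Poincar\'e complements to manifolds}\label{sec:C}

We now assume the hypotheses of Theorem~\ref{thm:C} and fix a Poincar\'e complement.

\subsection{Normal maps}

\begin{prop}\label{prop:normal}
There is a compact manifold ad $(V;V_\sigma)$ of dimension $d+1$ which is homotopy equivalent to $(C;L_\sigma)\times S^1$.
\end{prop}

\begin{proof}
The pair $(C,L)$ has no homology above degree $d$. So there is a degree map $H_d(C,L;\bbL)\to H_d(C,L;L_0(\bbZ))=\bbZ$, whose kernel is the image of $H_d(C,L;\bbL\langle1\rangle)$. There is a similar degree in symmetric $L$-theory. After inverting $2$, symmetrisation is an isomorphism, and it multiplies degrees by $8$.

By Lemma~\ref{lem:FJ}, after inverting $2$ the symmetric signature of the ad $(C;L_\sigma)$ is the assembly of a unique class $\alpha$. We claim that $\alpha$ has degree one. Transfer to $\pi$ preserves degrees and commutes with assembly and with signatures. So it suffices to treat the ad $(\wh C;S_\sigma)$. Its $L$-groups are those of the cofibre of $\wh Z_+\wedge\bbL\to\bbL(\bbZ\pi)$, and assembly is again bijective.

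Now $M$ is obtained from this ad by attaching the simply connected blocks $N_\sigma$. So the signature of the ad is the image of the symmetric signature of $M$. The latter is the assembly of the $L$-theoretic fundamental class of the manifold $M$, which has degree one. This proves the claim.

By Atiyah duality, $\alpha$ is an $\bbL[\frac12]$-orientation of the Spivak fibration of $(C,L)$. So the obstruction to a topological reduction vanishes after inverting $2$, by Fact~\ref{fact:Sullivan}. The pullback of this fibration to $\wh C$ is the restriction of the normal fibration of $M$, and has a reduction. By transfer, the obstruction also vanishes after inverting the odd number $|G|$. It is therefore zero, and there is a degree one normal map $f\colon(V',\partial V')\to(C,L)$.

Write $\theta(f)$ as the assembly of $s\in H_d(C,L;\bbL)$. The symmetrisation of $\theta(f)$ is the difference of the signatures of source and target. Hence, after inverting $2$, the symmetrisation of $s$ is $f_*[V']_{\bbL}-\alpha$, which has degree zero. So $s$ lifts to $H_d(C,L;\bbL\langle1\rangle)$. We can thus change $f$ so that $\theta(f)=0$, and Fact~\ref{fact:surgery} gives $V$.
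\end{proof}

\subsection{Removing the circle}

Let $\ov V\simeq C$ be the infinite cyclic cover of $V$, with boundary $E$ and deck transformation $\zeta$. Choose a continuous $t\colon\ov V\to\bbR$ with $t\circ\zeta=t+1$.

Rotating the circle once gives a face-preserving homotopy from $\mathrm{id}_V$ to itself. It lifts to a homotopy from $\mathrm{id}_{\ov V}$ to $\zeta$. Concatenating its translates gives a continuous family of face-preserving maps $h_s\colon\ov V\to\ov V$, for $s\in\bbR$. Since $V$ is compact, there is a constant $b$ with
\begin{equation}\label{eq:flow}
h_0=\mathrm{id},\qquad|t(h_sx)-t(x)-s|\leq b .
\end{equation}

Cut $\ov V=\ov V_-\cup_{V_0}\ov V_+$ along a compact bicollared hypersurface separating the two ends. Let $E_\pm$ and $E_0$ be the intersections with $E$. By \eqref{eq:flow}, the inclusions $\zeta^{\pm n}(\ov V_\pm,E_\pm)\subset(\ov V,E)$ form pro-homotopy equivalences as $n\to\infty$.

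The $\bbZ\Gamma$-chain complexes of $\ov V_\pm$ are perfect, because $C_*(\ov V_\pm,V_0)$ is a summand of $C_*(\ov V,V_0)$. The same holds for $E_\pm$, and for the halves of the faces over $\bbZ\Gamma_\sigma$. We write $[-]$ for classes in $\wt K_0(\bbZ\Gamma)$. They do not depend on the cut.

\begin{lem}\label{lem:K0}
One can choose $V$ so that $[\ov V_-]=0$.
\end{lem}

\begin{proof}
Put $x=[\ov V_-]$. Then $x+[\ov V_+]=[C]$, and $[C]\in A$. Indeed, if $G$ has prime order then $A=\wt K_0(\bbZ\Gamma)$ by Lemma~\ref{lem:FJ}. Otherwise, take a finite model $X$ for $\EG$. Then $C_*(\wt C,\wt L)\simeq C_*(X,X^{>1})$ is finite free, and so is its dual. We also have $[E_-]\in A$, by the sum formula over the faces.

Poincar\'e duality gives
\[
C_*(\ov V_+,V_0)\simeq\colim_nC^{d+1-*}(\ov V_+,E_+\cup\zeta^n\ov V_+).
\]
Together with the pro-equivalence above, this yields
\[
[\ov V_+]=(-1)^{d+1}\bigl([\ov V_+,E_+]-[\ov V,E]\bigr)^*=(-1)^d(x-[E_-])^* .
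\]
Hence $x\equiv(-1)^{d+1}x^*$ modulo $A$.

A homotopy equivalence of torsion $\tau$ changes $x$ by $\pm\beta(\tau)$. Here $\beta\colon\mathrm{Wh}(\Gamma\times\bbZ)\to\wt K_0(\bbZ\Gamma)$ is the Bass--Heller--Swan surjection, and $\beta(\ov\tau)=-\beta(\tau)^*$. Replace $V$ by the other end of an $h$-cobordism relative to $\partial V$. The resulting equivalence has torsion $\tau+(-1)^d\ov\tau$, for any $\tau$ we like. So we can add $y+(-1)^{d+1}y^*$ to $x$, for any $y$. By Lemma~\ref{lem:FJ} we may take $y\equiv-x/2$ modulo $A$, and so arrange that $x\in A$.

For a vertex $v$, the face $V_v$ has dimension $d\geq5$ and fundamental group $\Gamma_v\times\bbZ$. Attach to $V$ an $h$-cobordism on $V_v$ relative to $\partial V_v$. This preserves the homotopy type of the ad, and it changes $x$ by the image of any prescribed element of $\wt K_0(\bbZ\Gamma_v)$. These images generate $A$.
\end{proof}

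\begin{prop}\label{prop:U}
For such a $V$ and a suitable cut, there is a compact $d$-manifold $U_0\subset\ov V$ with boundary $E_0$ such that the inclusion of $U=U_0\cup_{E_0}E_+$ into $\ov V$ is a homotopy equivalence.
\end{prop}

\begin{proof}
The fundamental groups at the negative ends of $E$ and $\ov V$ are stable and finitely presented, by the pro-equivalence, and $\dim E\geq5$. By handle trading \cite[Ch.~III]{Sie65}, we can choose the cut so that $E_0\to E_-\to E$ and $\ov V_-\to\ov V$ are equivalences on fundamental groupoids. By van Kampen's theorem, so is $E_0\to E_+$.

Consider the manifold $O=\ov V\setminus E_-$, which is homotopy equivalent to $\ov V$. Let $\epsilon$ be its end other than $t\to+\infty$. At $\epsilon$, the boundary $\partial O=E_+\setminus E_0$ has a collar $E_0\times(0,1]$.

For large $n$ put $O_n=\zeta^{-n}\ov V_-\cup E_-$. Deleting $E_-$ from thin collar neighbourhoods of the $O_n$ gives a cofinal sequence of neighbourhoods of $\epsilon$, homotopy equivalent to the $O_n$. By van Kampen's theorem, $\pi_1O_n=\Gamma$. Since $O_n$ differs from $\zeta^{-n}\ov V_-$ by a compact manifold, it is finitely dominated with $[O_n]=[\ov V_-]=0$.

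Fact~\ref{fact:Sieb} gives a collar $U_0\times[0,\infty)$ of $\epsilon$ extending that of the boundary, with $\pi_1U_0=\Gamma$. Move the cut in $E$ to the parallel copy $\partial U_0$ of $E_0$. Then $\pi_1U=\Gamma$.

Finally, consider the inverse system $H_*(O,O'\cup\partial O;\bbZ\Gamma)$, where $O'$ runs through neighbourhoods of $\epsilon$. Along the collars it is constant, with value $H_*(\ov V,U;\bbZ\Gamma)$. Along the other cofinal sequence it is $H_*(\ov V,\zeta^{-n}\ov V_-\cup E;\bbZ\Gamma)$, which is pro-trivial by \eqref{eq:flow}. So $U\to\ov V$ is a homotopy equivalence.
\end{proof}

\subsection{Adding the singular set}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\wt V$ be the universal cover of $\ov V$, and let $\wt U,\wt E\subset\wt V$ be the preimages of $U$ and $E$. The collars of the faces identify $\wt E$ with $\bigcup_\sigma\wt E_\sigma\times\sigma$, where the diagram $\wt E_\sigma$ is equivalent to $S_\sigma$. Let $q\colon\wt E\to Z$ be the projection. On $\wt E$ we now use the maps $h_s\times\mathrm{id}_\sigma$, again denoted $h_s$. They are equivariant, commute with $q$, and satisfy \eqref{eq:flow} after enlarging $b$.

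Topologise $X=\wt U\sqcup Z$ by taking as a basis the open subsets of $\wt U$ and the sets
\[
X(B,a)=B\cup\{x\in\wt E\mid q(x)\in B,\ t(x)>a\},\qquad B\subset Z\text{ open},\ a\text{ large}.
\]
Topologise $X'=\wt E\sqcup Z$ in the same way. The two spaces agree near $Z$. The map $(q,t)\colon\wt E\to Z\times\bbR$ is proper. So $X$ is locally compact, separable, metrisable and finite-dimensional. The group $\Gamma$ acts on it properly and cocompactly, with singular set $Z$.

By \eqref{eq:flow}, $h_s$ extends by $h_\infty=q$ to an equivariant strong deformation retraction of $X'$ onto $Z$. It preserves $X'_B=B\cup q^{-1}B$, and it keeps $X(B,a+b)$ inside $X(B,a)$. In particular $X$ is locally contractible, and hence an ANR.

\emph{Local homology.} Let $z\in\mathring\sigma$ and $B=\st\sigma$. The space $X'_B\setminus z$ is covered by the open sets $q^{-1}B$ and $X'_{B\setminus z}\simeq B\setminus z$, which meet in $q^{-1}(B\setminus z)$. So the local chain complex of $X$ at $z$ is the cone of
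\[
C_*(q^{-1}B,q^{-1}(B\setminus z))\to C_*(B,B\setminus z).
\]
Over $B$, the map $q$ is a product with $\mathring\sigma$. This cone is therefore the $|\sigma|$-fold shift of the cone of $C_*(S_\sigma,\partial S_\sigma)\to C_*(D_\sigma,\partial D_\sigma)$. It equals $C_*(N_\sigma,\dot N_\sigma)[|\sigma|]\simeq\bbZ[d]$. Thus $X$ is a homology $d$-manifold.

\emph{Disjoint discs.} Let $B$ be a small conical neighbourhood of $z$. Then $q^{-1}B\simeq S_\sigma$ is simply connected. So a $0$-sphere or loop in $X(B,a+b)\setminus Z$ bounds a disc in $q^{-1}B$. Applying $h_s$ for large $s$ shows that it bounds in $X(B,a)\setminus Z$. Hence the closed nowhere dense set $Z$ is locally $1$-co-connected, and every map of a $2$-disc to $X$ can be approximated by maps to $\wt U$. General position in $\wt U$ gives the disjoint discs property. By Fact~\ref{fact:recognition}, $X$ is a manifold.

\emph{Homotopy type.} Put $X''=X(Z,a)$. The invariant open covers $X=\wt U\cup X''$ and $X'=\wt E\cup X''$ both have intersection $X''\setminus Z$. Using Proposition~\ref{prop:U}, we get $\Gamma$-homotopy equivalences of homotopy pushouts
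\[
X\simeq\wt V\cup_{X''\setminus Z}X''\simeq\wt V\cup_{\wt E}X'\simeq\wt C\cup_{\wt L}\wt N\simeq\EG .\qedhere
\]
\end{proof}

\section{Applications to the Nielsen realisation problem}\label{sec:app}

Let $X$ be a model provided by Theorem~\ref{thm:A}. By the Borel conjecture for $\pi$, there is a homeomorphism $X/\pi\cong M$ inducing the identity on $\pi$. So the residual action of $G$ gives an action on $M$ which realises \eqref{eq:ext}.

\begin{proof}[Proof of Corollary~\ref{cor:Cp}]
Necessity is Smith's theorem. For sufficiency, let $Z_F$ be the universal cover of the component of $Z_0$ corresponding to $F$. The group $N_\Gamma F$ acts on it through $W_\Gamma F$. Then $Z=\coprod_F\Gamma\times_{N_\Gamma F}Z_F$ is a singular model with $Z^F=Z_F$ and $Z/\pi=Z_0$, and Theorem~\ref{thm:A} applies.

If $\Gamma$ is pseudofree, all $W_\Gamma F$ are trivial. There are only finitely many conjugacy classes of subgroups of order $p$ \cite[IX.13.2]{Bro82}, so we can take $Z_0$ to be a finite set.
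\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Let $X$ be the given model. The group $\Gamma'=\bbZ[G]^r\rtimes\Gamma$ is an extension of the Farrell--Jones group $\bbZ[G]^r\times\pi$ by $G$. The space $X\times\bbR[G]^r$, equivariantly triangulated, is a cocompact simplicial model for $\underline E\Gamma'$.

A subgroup of order $p$ with image $F\leq\Gamma$ has as its fixed set the product of $X^F$ with an affine space of dimension $r|G|/p$. So the Smith condition holds, and the singular set has dimension at most $\dim X+r|G|/3$. This is less than $(d+r|G|)/2$ for large $r$, and Theorem~\ref{thm:A} applies.
\end{proof}

\end{document}
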